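\documentclass[12pt, leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{Cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ep}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rem}{\medskip \noindent \textbf{Remark: }}

\title{global fixed points of small symplectic actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed symplectic manifold of non-zero Euler characteristic. We
show that two commuting symplectic diffeomorphisms that are $C^1$ close to the
identity have a common fixed point, in every dimension. In dimension four the
same holds for any number of commuting symplectic diffeomorphisms that are $C^r$
close to the identity, for a fixed $r$. These are higher dimensional analogues of
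Bonatti's theorem for surfaces. They give global fixed points for abelian-by-cyclic
groups $\Gamma_A$ in cases where $A$ has eigenvalues of modulus one.
\end{abstract}

\maketitle

\section{introduction}

On a closed manifold of non-zero Euler characteristic, a diffeomorphism close to
the identity has a fixed point. It is much harder to decide when several such
diffeomorphisms have a fixed point in common. For surfaces there is a
well developed theory. Lima \cite{lima} proved that commuting flows have a common
fixed point, and Plante \cite{plante} extended this to nilpotent Lie groups.
Bonatti \cite{bon1}, \cite{bon2} settled a conjecture of Rosenberg by proving the
discrete version: commuting surface diffeomorphisms that are $C^1$ close to the
identity have a common fixed point. Firmo \cite{firmo} showed that one neighborhood
of the identity works for any number of generators. Further results for abelian and
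nilpotent groups are due to Handel \cite{handel}, Druck, Fang and Firmo \cite{dff},
Franks, Handel and Parwani \cite{fhp}, and Rib\'on \cite{ribon}.

Through suspension, the question is one about the persistence of a compact leaf when
the foliation of $M\times \mathbb{T}^k$ by tori is perturbed. The arguments for
surfaces rely on the topology of the plane, and much less is known when $M$ has
higher dimension. Bonatti \cite{bon4} treated two commuting real analytic vector
fields on a four-manifold; see \cite{bs} for an account of the problem. For discrete
groups, the methods of Thurston \cite{thurston} and Bonatti \cite{bon3} give a global
fixed point in any dimension when the first Betti number of the group is at most one.

This is also the situation in the rigidity theorem of McCarthy \cite{mcc}. Given a
non-singular integer matrix $A$, let
$$\Gamma_A=\Big\langle a,b_1,\dots,b_n \ \Big|\ b_ib_j=b_jb_i,\
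ab_ia^{-1}=\prod_j b_j^{A_{ij}}\Big\rangle .$$
McCarthy showed that if $A$ has no eigenvalue of modulus one, then the $b_i$ act
trivially in every action that is $C^1$ close to the trivial one. Fixed points of $a$
are then global. Her theorem was extended to other semidirect products in
\cite{bkkt}. Once $1$ is an eigenvalue of $A$ the group surjects onto $\mathbb{Z}^2$,
and the search for a fixed point contains Rosenberg's problem in the dimension of $M$.

We solve that problem for symplectic actions of $\mathbb{Z}^2$ in all dimensions, and
for symplectic actions of all abelian groups in dimension four. Throughout,
$(M,\omega)$ is a closed connected symplectic manifold. We fix a compatible almost
complex structure $J$, and measure distances with the metric
$\langle u,v\rangle=\omega(u,Jv)$. The distances $d_{C^r}$ between diffeomorphisms are
computed in a fixed finite atlas. An action of a finitely generated group is
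\textit{$C^r$ small} if the elements of a fixed finite generating set act by
diffeomorphisms sufficiently $C^r$ close to the identity. The diffeomorphisms are not
assumed to be Hamiltonian.

\begin{theorem}\label{thm.two}
Suppose $\chi(M)\neq0$. There are $\ep>0$ and $C>0$ with the following property.
If $f$ and $g$ are symplectic $C^1$ diffeomorphisms within $\ep$ of the identity in
the $C^1$ distance, then some $x\in M$ satisfies
$$d(x,f(x))^2+d(x,g(x))^2\leq C\, d_{C^0}(fg,gf).$$
In particular, if $f$ and $g$ commute then they have a common fixed point.
\end{theorem}

\begin{theorem}\label{thm.four}
Suppose $\dim M=4$ and $\chi(M)\neq0$, and let $r=400$. There is $\ep>0$ such that
every family of pairwise commuting symplectic $C^r$ diffeomorphisms, each within
$\ep$ of the identity in the $C^r$ distance, has a common fixed point.
\end{theorem}

\rem The family in Theorem \ref{thm.four} may be infinite, and $\ep$ does not depend on
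its size. We have not tried to optimize $r$. The exponent $2$ in Theorem
\ref{thm.two} is optimal: the time-$t$ maps of two Hamiltonians with no common
critical point commute up to $O(t^2)$, while every point is moved a distance
comparable to $t$ by one of them. Translations of a torus show that the condition
on $\chi(M)$ cannot be dropped. Half-turns of $S^2$ about perpendicular axes show
that closeness to the identity cannot be dropped either.

We do not settle the problem for diffeomorphisms that preserve no symplectic form,
nor the case of three or more symplectic generators in dimension at least six.

\medskip
The conclusions extend to many non-abelian groups.

\begin{theorem}\label{thm.groups}
Suppose $\chi(M)\neq 0$, and let $\Gamma$ be a finitely generated group.
\begin{enumerate}
\item If $H_1(\Gamma;\R)$ has dimension two and
$[\Gamma,\Gamma]/[\Gamma,[\Gamma,\Gamma]]$ is finite, then every $C^1$ small
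symplectic action of $\Gamma$ on $M$ has a global fixed point.
\item If $\dim M=4$ and $H_1(\Gamma;\R)$ is spanned by pairwise commuting elements of
$\Gamma$, then every $C^{400}$ small symplectic action of $\Gamma$ on $M$ has a global
fixed point.
\end{enumerate}
\end{theorem}

\begin{Cor}\label{cor.abc}
Suppose $\chi(M)\neq0$. If $1$ is a simple eigenvalue of $A$, then every $C^1$ small
symplectic action of $\Gamma_A$ on $M$ has a global fixed point. If $\dim M=4$ and $1$
is a semisimple eigenvalue of any multiplicity, the same holds for $C^{400}$ small
symplectic actions. No condition is placed on the other eigenvalues.
\end{Cor}

Several ideas used below have earlier sources. The function $\Theta_w$ of Section
\ref{sec.area} is a local form of the cocycle of Ismagilov, Losik and Michor
\cite{ilm}, studied further by Gal and K\k{e}dra \cite{gk}. The way we use it is an
elementary counterpart of the fact that a holomorphic curve of zero area is constant
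\cite{gromov}. Tonkonog \cite{tonk} used holomorphic sections over a torus to relate
the Floer cohomologies of two commuting symplectomorphisms; we use no Floer theory.
Approximating a map close to the identity by a flow is classical in averaging theory
\cite{nei}, though we need an error that is small compared with the displacement at
each individual point. Lemma \ref{lem.sard} is a form of Yomdin's quantitative Sard
theorem \cite{yomdin}.

\section{Preliminary Tools}

Fix a finite atlas of Darboux charts whose transition maps have bounded derivatives of
each order, such that every point is a definite distance inside some chart. A
\textit{chart at $x$} is such a chart, translated so that $x=0$. The letter $C$, and the
constants in $O(\cdot)$, denote positive constants that may change from line to line.
They never depend on $x$, on $\ep$, or on the particular diffeomorphisms, and $\ep$
is always taken small compared with them.

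Let $\cS$ be a finite set of diffeomorphisms within $\ep$ of the identity in the $C^1$
distance. For $s\in\cS$ put
$$u_s(x)=\exp_x^{-1}(s(x)),\qquad \mu(x)=\max_{s\in\cS}|u_s(x)|.$$
Thus $u_s$ is a continuous vector field, $\mu\le C\ep$, the function $\mu$ is
$C\ep$-Lipschitz, and the zeros of $\mu$ are the common fixed points. The first
lemma is due to Bonatti, following Thurston; compare \cite[Lemma 2.2]{mcc}.

\begin{Lem}\label{lem.sum}
Let $w=s_k\cdots s_1$ be a word in $\cS\cup\cS^{-1}$, and let $x_j=s_j\cdots s_1(x)$.
Put $v_j=\pm u_s(x)$ when $s_j=s^{\pm1}$. In a chart at $x$,
$$x_j=v_1+\cdots+v_j+O(\ep\mu(x)),$$
with a constant that depends on $k$.
\end{Lem}

\begin{proof}
In the chart, $s^{\pm1}-id$ is $C\ep$-Lipschitz, and its value at $0$ is
$\pm u_s(x)+O(\ep\mu(x))$. By induction $|x_{j-1}|\le C\mu(x)$, and so
$x_j-x_{j-1}=v_j+O(\ep\mu(x))$.
\end{proof}

\begin{Lem}\label{lem.span}
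Let $\cS$ be a finite generating set of $\Gamma$, and let $T\subset\cS$ span
$H_1(\Gamma;\R)$. For every $C^1$ small action of $\Gamma$ we have
$\mu\le C\max_{t\in T}|u_t|$. In particular, a common fixed point of $T$ is a global
fixed point.
\end{Lem}

\begin{proof}
For each $s\in\cS$, some power $s^q$ with $q\geq1$ is the product of a word in $T$ and
an element of $[\Gamma,\Gamma]$. Applying Lemma \ref{lem.sum} to this relation gives
$qu_s=\sum_{t\in T} n_tu_t+O(\ep\mu)$, with fixed integers $n_t$. Take the maximum
over $s$ and absorb the error.
\end{proof}

The next lemma is needed only for Theorem \ref{thm.four}. It says that for most values
of a parameter, every approximate solution of a polynomial system can be made to
follow the parameter at a controlled speed.

\begin{Lem}\label{lem.sard}
Let $\Psi:[-1,1]^4\times[-1,1]\to\R^8$ be a polynomial map of degree at most $d$, and
let $\Lambda\geq1$. Call $t\in[-1,1]$ exceptional if there is $z\in[-1,1]^4$ with
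$|\Psi(z,t)|\le1$ for which no $w\in\R^4$ satisfies
$$|w|\le\Lambda\quad\text{and}\quad
|\partial_t\Psi(z,t)+D_z\Psi(z,t)w|\le\Lambda .$$
The exceptional set has measure at most $C/\Lambda$, where $C$ depends only on $d$.
\end{Lem}

\begin{proof}
The condition on $(z,t)$ is semialgebraic, jointly with $\Lambda$ and the coefficients
of $\Psi$. By definable choice we may select a witness $z(t)$ for each exceptional $t$,
semialgebraically in $t$ and in these parameters. By the monotonicity theorem and
uniform finiteness \cite[Chapters 3, 6 and 7]{vdd}, the exceptional set is a union of
points and intervals, in number bounded in terms of $d$, such that on each interval
all coordinates of $z(t)$ and of $\Psi(z(t),t)$ are $C^1$ and monotone. These
coordinates lie in $[-1,1]$. Hence the integral of
$$|z'(t)|+\Big|\frac{d}{dt}\Psi(z(t),t)\Big|$$
over the intervals is at most $C$. The integrand exceeds $\Lambda$, since otherwise
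$w=z'(t)$ would satisfy both inequalities.
\end{proof}

\section{Overview of Proof of Theorems \ref{thm.two} and \ref{thm.four}}

Consider first two commuting symplectic vector fields $X$ and $Y$. The function
$\omega(X,Y)$ is constant, and
\begin{equation}\label{eq.J}
|X\pm JY|^2=|X|^2+|Y|^2\mp2\omega(X,Y).
\end{equation}
Both fields $X\pm JY$ have zeros, by the Poincar\'e-Hopf theorem. For one choice of
sign the last term of \eqref{eq.J} is non-negative, and a zero of that field is a
common zero of $X$ and $Y$.

For diffeomorphisms we would like to use $u_f$ and $u_g$ in place of $X$ and $Y$. The
danger is that $\mu$ may be far smaller at some points than at others, so that an
error made in one part of $M$ overwhelms the displacements in another. We avoid this
by finding a function that is \textit{exactly} constant when $f$ and $g$ commute, and
that agrees with $\omega(u_g,u_f)$ at each point $x$ up to $O(\ep\mu(x)^2)$. This proves
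Theorem \ref{thm.two}.

With more than two generators, \eqref{eq.J} gives a common zero of any two linear
combinations of them, and we must show that two suitable combinations vanish together
only where all the generators do. We replace each generator by a vector field whose
time-one map agrees with it up to a high power of $\mu(x)$. Theorem \ref{thm.two} is
used to show that $\omega$ vanishes on these fields to the same accuracy. We then choose
two combinations at random. At a common near-zero of the two, Lemma \ref{lem.sard}
produces six tangent vectors on which $\omega\wedge\omega\wedge\omega$ does not vanish.
This is impossible in dimension four, and it is the only essential use of the
dimension.

\section{Displacement Around a Commutator}\label{sec.area}

Assume now that the elements of $\cS$ are symplectic. Let $F$ be the free group on
$\cS$, and fix a word $w=s_k\cdots s_1$ in $[F,F]$. Each generator has exponent sum zero
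in $w$. We also write $w$ for the corresponding diffeomorphism. Constants in this
section may depend on $k$.

Given $x\in M$, take a ball about $x$ of a fixed small radius, and a smooth primitive
$\lambda$ of $\omega$ on it. For $s\in\cS$ the continuous form $s^*\lambda-\lambda$ has
integral zero around every small triangle, by Stokes' theorem. So on a slightly smaller
ball there is a $C^1$ function $K_s$ with
$$dK_s=s^*\lambda-\lambda .$$
Put $K_{s^{-1}}=-K_s\circ s^{-1}$, so that the same equation holds for $s^{-1}$. Let
$c_x$ be the short geodesic from $x$ to $w(x)$. With $x_0=x$ and $x_j$ as in Lemma
\ref{lem.sum}, define
$$\Theta_w(x)=\sum_{j=1}^kK_{s_j}(x_{j-1})-\int_{c_x}\lambda .$$
Adding a constant to some $K_s$ does not change $\Theta_w$, because the exponent sums
vanish. Replacing $\lambda$ by $\lambda+d\phi$ adds $\phi\circ s-\phi$ to $K_s$, and so
adds $\phi(w(x))-\phi(x)$ to both the sum and the integral. Therefore $\Theta_w$ is a
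well defined function on all of $M$.

\begin{Lem}\label{lem.osc}
For all $x,x'\in M$ we have $|\Theta_w(x')-\Theta_w(x)|\le C\,d_{C^0}(w,id)$.
\end{Lem}

\begin{proof}
Suppose first that $x$ and $x'$ are joined by a short geodesic $\gamma$, so that one
choice of $\lambda$ and of the $K_s$ serves along $\gamma$. The differential of the sum
in the definition of $\Theta_w$ telescopes to $w^*\lambda-\lambda$. Hence
$$\Theta_w(x')-\Theta_w(x)=\int_{c_x}\lambda+\int_{w\gamma}\lambda
-\int_{c_{x'}}\lambda-\int_\gamma\lambda .$$
Up to sign, this is the integral of $\omega$ over the $C^1$ strip swept out by the
geodesics $c_y$ with $y\in\gamma$. The area of the strip is at most
$C\,d_{C^0}(w,id)$. Any two points of $M$ are joined by a bounded number of short
geodesics.
\end{proof}

For $f,g\in\cS$ write $[f,g]=g^{-1}f^{-1}gf$.

\begin{Lem}\label{lem.area}
Suppose $w=[f,g]^qw'$ with $w'\in[F,[F,F]]$. Then for every $x\in M$,
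$$\Theta_w(x)=q\,\omega(u_g(x),u_f(x))+O(\ep\mu(x)^2).$$
\end{Lem}

\begin{proof}
Work in a chart at $x$, write $\mu=\mu(x)$, and take $\lambda=\frac12\omega(z,dz)$ and
$K_s(0)=0$ for $s\in\cS$. If $s=id+h$ then
$$s^*\lambda-\lambda=\tfrac12\omega(h(z),dz)+\tfrac12\omega(s(z),Dh(z)\,dz).$$
For $|z|\le C\mu$ the right side is $\frac12\omega(u_s(x),dz)+O(\ep\mu)$. It follows that
$$K_{s^{\pm1}}(z)=\tfrac12\omega(\pm u_s(x),z)+O(\ep\mu^2)\qquad (|z|\le C\mu).$$
By Lemma \ref{lem.sum} the geodesic $c_x$ has length $O(\ep\mu)$, so its contribution
is $O(\ep\mu^2)$. Using Lemma \ref{lem.sum} once more,
$$\Theta_w(x)=\frac12\sum_{i<j}\omega(v_j,v_i)+O(\ep\mu^2).$$
Give $T_xM\times\R$ the Heisenberg product
$(v,t)(v',t')=(v+v',t+t'+\frac12\omega(v,v'))$, and map $F$ to this group by
$s\mapsto(u_s(x),0)$. The main term above is the last coordinate of the image of $w$.
The homomorphism kills $[F,[F,F]]$, and sends $[f,g]$ to $(0,\omega(u_g(x),u_f(x)))$.
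\end{proof}

\section{Proof of Theorem \ref{thm.two}}\label{sec.two}

We prove Theorem \ref{thm.two} and the first part of Theorem \ref{thm.groups}
together.

\begin{proof}
Suppose that $w=[f,g]^qw'$ as in Lemma \ref{lem.area}, with $q\geq1$, and that
\begin{equation}\label{eq.dom}
\mu\le C\max\{|u_f|,|u_g|\}.
\end{equation}
Since $\chi(M)\neq0$, the continuous vector field $u_f\pm Ju_g$ has a zero $x_\pm$. At
that point $|u_f|=|u_g|\geq\mu/C$ and $\omega(u_g,u_f)=\mp|u_g|^2$. For small $\ep$,
Lemma \ref{lem.area} gives
\begin{equation}\label{eq.signs}
\Theta_w(x_+)\le-\mu(x_+)^2/C,\qquad \Theta_w(x_-)\geq\mu(x_-)^2/C .
\end{equation}
Subtracting, and applying Lemma \ref{lem.osc}, we obtain
\begin{equation}\label{eq.main}
\mu(x_+)^2+\mu(x_-)^2\le C\,d_{C^0}(w,id).
\end{equation}

For Theorem \ref{thm.two}, take $\cS=\{f,g\}$ and $w=[f,g]$. Then \eqref{eq.dom} is
trivial, and $d_{C^0}(w,id)\le C\,d_{C^0}(fg,gf)$.

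For Theorem \ref{thm.groups}(1), choose $f,g\in\Gamma$ spanning $H_1(\Gamma;\R)$ and
add them to the generating set. Lemma \ref{lem.span} gives \eqref{eq.dom}. By
hypothesis some power $[f,g]^q$ with $q\geq1$ lies in $[\Gamma,[\Gamma,\Gamma]]$. So
there is $w'\in[F,[F,F]]$ such that $w=[f,g]^qw'$ is trivial in $\Gamma$. The right side
of \eqref{eq.main} is then zero, and $x_+$ is a global fixed point.
\end{proof}

We record a consequence for later use. If $f$ and $g$ commute, then $\Theta_{[f,g]}$
is constant by Lemma \ref{lem.osc}, and the constant is zero by \eqref{eq.signs}.
Written out, this says that for any choice of local primitives,
\begin{equation}\label{eq.K}
K_f\circ g-K_f=K_g\circ f-K_g .
\end{equation}

\section{Logarithms of Commuting Maps}\label{sec.log}

From now on $\dim M=4$, $\chi(M)\ne0$, and $d=170$. Note that $r\geq2d+3$. Let $\cS$ be
a finite family as in Theorem \ref{thm.four}, and assume that it has no common fixed
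point, so that $\mu>0$ everywhere. No constant in this section or the next depends on
the cardinality of $\cS$.

Fix $x\in M$ and a chart at $x$. Set $\delta=\mu(x)^{1/2}\le C\sqrt\ep$, and let $B_R$
be the ball of radius $R\delta$ about $x$. Only finitely many values of $R$ will
occur. If $\tau$ is a vector valued function whose $C^d$ norm near $x$ is at most $C$,
then
\begin{equation}\label{eq.markov}
\delta^j\sup_{B_R}|D^j\tau|\le C_R\Big(\sup_{B_1}|\tau|+\delta^d\Big),
\qquad 0\le j\le d .
\end{equation}
To see this, replace $\tau$ by its Taylor polynomial of degree $d-1$, rescale by
$\delta$, and use that all norms on a finite dimensional space are equivalent.

In this section, $\tau=O(\delta^k)$ means that the bound holds on each $B_R$. By
\eqref{eq.markov}, if $\tau$ is bounded in $C^d$ and $k\le d$, it is enough to check the
bound on $B_1$, and it implies $D\tau=O(\delta^{k-1})$. The next lemma shows that
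averaging over short distances loses no information.

\begin{Lem}\label{lem.avg}
Let $\tau$ be bounded in $C^d$, let $k\le d$, and let
$$\bar\tau(y)=\int E_\sigma(y)\,\tau(h_\sigma(y))\,d\sigma$$
be an average over a probability space. Assume that for $y\in B_1$ the maps $h_\sigma$
and the matrices $E_\sigma$ satisfy $|h_\sigma(y)-y|\le C\sqrt\ep\,\delta$ and
$|E_\sigma(y)-I|\le C\sqrt\ep$. If $\bar\tau=O(\delta^k)$ then $\tau=O(\delta^k)$.
\end{Lem}

\begin{proof}
By \eqref{eq.markov},
$$\sup_{B_1}|\tau-\bar\tau|\le C\sqrt\ep\sup_{B_2}(|\tau|+\delta|D\tau|)
\le C\sqrt\ep\Big(\sup_{B_1}|\tau|+\delta^d\Big).$$
For small $\ep$ this gives $\sup_{B_1}|\tau|\le2\sup_{B_1}|\bar\tau|+\delta^d$.
\end{proof}

Call a vector field $X$ defined near $x$ \textit{slow} if $\|X\|_{C^{d+1}}\le C\ep$ and
$|X(x)|\le C\sqrt\ep\,\delta$. For $0\le s\le1$ its flow $\phi_X^s$ moves points of
$B_R$ by $O(\sqrt\ep\,\delta)$, and has derivative $I+O(\ep)$. We call $X$ a
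\textit{logarithm of $f$ at $x$} if it is slow and $\phi_X^1-f=O(\delta^d)$. This notion
does not depend on the chart.

\begin{Lem}\label{lem.unique}
Let $X$ be a logarithm of $f$ at $x$. A slow field $X'$ is a logarithm of $f$ at $x$ if
and only if $X'-X=O(\delta^d)$.
\end{Lem}

\begin{proof}
Differentiating $\phi_X^{1-s}\circ\phi_{X'}^s$ in $s$ gives
$$\phi_{X'}^1(y)-\phi_X^1(y)=\int_0^1D\phi_X^{1-s}(\phi_{X'}^s(y))\,
(X'-X)(\phi_{X'}^s(y))\,ds .$$
One implication is immediate, and the other is Lemma \ref{lem.avg}.
\end{proof}

\begin{Lem}\label{lem.exist}
For each $f\in\cS$ there is a vector field $X_f$ on $M$, with
$\|X_f\|_{C^{d+3}}\le C\ep$, that is a logarithm of $f$ at every point. If
$|u_f(x)|=\mu(x)$, then $|X_f(x)|\geq\mu(x)/C$.
\end{Lem}

\begin{proof}
Let $\mathcal P$ be the space of polynomial vector fields on $\R^4$ of degree at most
$d$. The map that sends $Y\in\mathcal P$ to the $d$-jet of $\phi_Y^1-id$ at $0$ is
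smooth near $Y=0$. It fixes $0$, and its derivative there is the identity. So it has
a smooth local inverse.

Fix a chart. For each $y$ in it we obtain a polynomial field $Y_y$, with coefficients
$O(\ep)$, whose time-one map has the same $d$-jet as $f$ at $y$. The field $Y_y$,
written in coordinates centered at $y$, is a fixed smooth function of the $d$-jet of
$f-id$ at $y$. Hence $\tilde X(y)=Y_y(y)$ defines a vector field with
$\|\tilde X\|_{C^{d+3}}\le C\ep$.

Any field $Y$ with $C^1$ norm $O(\ep)$ satisfies
\begin{equation}\label{eq.step}
\phi_Y^1(y)-y=Y(y)+O(\ep|Y(y)|).
\end{equation}
Thus $|Y_y(y)|\le2|f(y)-y|$. If $y\in B_R$, this is at most
$C(\delta^2+\ep\delta)$, so $Y_y$ is slow at $x$. By Taylor's theorem $Y_y$ is a
logarithm of $f$ at $x$, with constants uniform in $y$. Lemma \ref{lem.unique} gives
$Y_y-Y_x=O(\delta^d)$. Evaluating at $y$, we find that $\tilde X-Y_x=O(\delta^d)$.
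Therefore $\tilde X$ is a logarithm of $f$ at $x$.

Let $X_f$ be obtained by gluing the fields $\tilde X$ of the different charts with a
fixed partition of unity. Near any $x$ these fields agree up to $O(\delta^d)$, by Lemma
\ref{lem.unique}, so $X_f$ is again a logarithm of $f$ at $x$. The last assertion follows
from \eqref{eq.step}.
\end{proof}

\begin{Lem}\label{lem.rel}
Let $f,g\in\cS$, and put $X=X_f$ and $Y=X_g$. At every point of $M$, each of
$$[X,Y],\qquad D[X,Y],\qquad L_X\omega,\qquad\omega(X,Y)$$
is bounded by $C\mu^{84}$.
\end{Lem}

\begin{proof}
Fix $x$. Since $\delta^{d-2}=\mu(x)^{84}$, it suffices to show that $[X,Y]$, $L_X\omega$
and $\omega(X,Y)$ are $O(\delta^{d-1})$. Write $\phi^s$ and $\psi^t$ for the flows of $X$
and $Y$. By \eqref{eq.markov}, the maps $\phi^1$ and $\psi^1$ agree with $f$ and $g$, together
with their first derivatives, up to $O(\delta^{d-1})$.

The field $g^*X$ is slow, and its time-one map is $g^{-1}\phi^1g=f+O(\delta^d)$, because
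$f$ and $g$ commute. By Lemma \ref{lem.unique}, $g^*X-X=O(\delta^d)$. Hence
$$\int_0^1(\psi^t)^*[Y,X]\,dt=(\psi^1)^*X-X=O(\delta^{d-1}).$$
Similarly, since $f^*\omega=\omega$,
$$\int_0^1(\phi^s)^*L_X\omega\,ds=(\phi^1)^*\omega-\omega=O(\delta^{d-1}).$$
Lemma \ref{lem.avg} now gives the bounds for $[X,Y]$ and $L_X\omega$. The first of them
implies that $(\psi^t)^*X-X=O(\delta^{d-1})$, and so
\begin{equation}\label{eq.comm}
\phi^s\psi^t=\psi^t\phi^s+O(\delta^{d-1}),\qquad 0\le s,t\le1 .
\end{equation}

It remains to bound $\omega(X,Y)$. Let $\lambda=\frac12\omega(z,dz)$. The differential of
$L_X\lambda$ is $L_X\omega=O(\delta^{d-1})$. The radial homotopy formula of the
Poincar\'e lemma therefore gives a function $G$, and likewise a function $H$, bounded
in $C^2$, with
$$L_X\lambda=dG+O(\delta^d),\qquad L_Y\lambda=dH+O(\delta^d).$$
Then
$$dK_f=(\phi^1)^*\lambda-\lambda+O(\delta^{d-1})
=d\int_0^1G\circ\phi^s\,ds+O(\delta^{d-1}).$$
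So $K_f$ equals $\int_0^1G\circ\phi^s\,ds$, up to a constant and an error
$O(\delta^d)$. Using \eqref{eq.comm}, and writing $\approx$ for equality up to
$O(\delta^{d-1})$, we get
$$K_f\circ g-K_f\approx\int_0^1(G\circ\psi^1\phi^s-G\circ\phi^s)\,ds
=\int_0^1\!\!\int_0^1(YG)\circ\psi^t\phi^s\,dt\,ds .$$
In the same way,
$$K_g\circ f-K_g\approx\int_0^1\!\!\int_0^1(XH)\circ\psi^t\phi^s\,dt\,ds .$$
The two left sides are equal, by \eqref{eq.K}. Moreover
$$YG-XH\approx(L_X\lambda)(Y)-(L_Y\lambda)(X)=\omega(X,Y)-\lambda([X,Y])
\approx\omega(X,Y).$$
Thus the average of $\omega(X,Y)\circ\psi^t\phi^s$ over the unit square is
$O(\delta^{d-1})$. Lemma \ref{lem.avg} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm.four}}

\begin{proof}
Fixed point sets are compact, so it is enough to treat a finite family $\cS$. Suppose
that it has no common fixed point, and keep the notation of Section \ref{sec.log}. We
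will construct a vector field without zeros.

\medskip\noindent\textit{Step 1: a cover adapted to $\mu$.}
For each integer $j$, choose a maximal $c2^{-j}$-separated subset of
$\{2^{-j-1}<\mu\le2^{-j}\}$, where $c$ is a small constant depending on $M$. It has at
most $C2^{4j}$ points. Let $x_i$ run over all the chosen points. There are finitely
many, since $\mu$ has a positive minimum. Put $\mu_i=\mu(x_i)$. As $\mu\le C\ep$,
\begin{equation}\label{eq.sum}
\sum_i\mu_i^5\le C\ep\le 1 .
\end{equation}
Let $Q_i$ be the cube $[-\mu_i,\mu_i]^4$ in a chart at $x_i$. For $c$ small these cubes
cover $M$. Choose $f_i\in\cS$ with $|u_{f_i}(x_i)|=\mu_i$, and put $Y_i=X_{f_i}$. Since
$\mu$ and $Y_i$ are $C\ep$-Lipschitz, Lemma \ref{lem.exist} gives
\begin{equation}\label{eq.big}
\mu_i/2\le\mu\le2\mu_i\quad\text{and}\quad|Y_i|\geq\mu_i/C\qquad\text{on }Q_i .
\end{equation}

\medskip\noindent\textit{Step 2: two generic combinations.}
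Given $t_i,t_i'\in[-1,1]$, set
$$X=\sum_it_i\mu_i^5Y_i,\qquad X'=\sum_it'_i\mu_i^5Y_i .$$
By \eqref{eq.sum}, these fields have $C^{d+3}$ norm at most $C\ep$, and the bounds of
Lemma \ref{lem.rel} hold for any two fields among $X$, $X'$ and the $Y_i$.

For each $i$, let $P$ and $P'$ be the Taylor polynomials of $X$ and $X'$ at $x_i$, of
degree $d-1$, and define
$$\Psi_i(z)=\frac{1}{2\mu_i^{41}}\big(P(\mu_iz),P'(\mu_iz)\big),\qquad z\in[-1,1]^4 .$$
With the other parameters fixed, this is a polynomial of degree at most $d$ in
$(z,t_i)$, and also in $(z,t_i')$. Apply Lemma \ref{lem.sard} to each of these, with
$\Lambda=\mu_i^{-5}$. If the parameters are chosen independently and uniformly, the
probability that $t_i$ or $t_i'$ is exceptional for $\Psi_i$ is at most $C\mu_i^5$. These
events are semialgebraic, hence measurable. By \eqref{eq.sum} their probabilities have sum
less than one when $\ep$ is small. Fix parameters for which none of them occurs.

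\medskip\noindent\textit{Step 3: $|X|+|X'|>\mu_i^{41}$ on $Q_i$.}
Suppose instead that $|X(y)|+|X'(y)|\le\mu_i^{41}$ at some $y\in Q_i$, with norms taken
in the chart. Abbreviate
$$m=\mu_i,\qquad Y=Y_i(y),\qquad L=DX(y),\qquad L'=DX'(y).$$
On $Q_i$, the fields and their first derivatives differ from their Taylor
approximations by $O(m^{d-1})$. In particular $|\Psi_i(y/m)|\le1$. Since $t_i$ is not
exceptional, there is $w_0$ with $|w_0|\le m^{-5}$ and
$$m^5Y+mLw_0=O(m^{36}),\qquad mL'w_0=O(m^{36}).$$
Put $w=-m^{-4}w_0$, and obtain $w'$ from $t_i'$ in the same way. Then
$|w|,|w'|\le m^{-9}$, and
\begin{equation}\label{eq.w}
\begin{aligned}
Lw&=Y+O(m^{31}),& L'w&=O(m^{31}),\\
Lw'&=O(m^{31}),& L'w'&=Y+O(m^{31}).
\end{aligned}
\end{equation}
Because $X(y)$ and $X'(y)$ are $O(m^{41})$, the bounds on $[X,Y_i]$, $[X',Y_i]$ and
$D[X,X']$ give
\begin{equation}\label{eq.L}
LY=O(m^{41}),\qquad L'Y=O(m^{41}),\qquad LL'-L'L=O(m^{41}).
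\end{equation}
The form $\omega$ is constant in the chart, so the bound on the Lie derivatives of $\omega$
reads
\begin{equation}\label{eq.ham}
\omega(La,b)=-\omega(a,Lb)+O(m^{84}|a||b|),
\end{equation}
and likewise for $L'$.

Choose a unit vector $v$ with $\omega(v,Y)=|Y|$, and put $p=Lv$ and $p'=L'v$. We estimate
$\omega$ on the six vectors $v,Y,p,p',w,w'$. From \eqref{eq.L} and \eqref{eq.ham},
$$\omega(Y,p)=O(m^{41}),\qquad\omega(Y,p')=O(m^{41}).$$
From \eqref{eq.w} and \eqref{eq.ham},
$$\omega(Y,w)=\omega(L'w',w)+O(m^{22})=-\omega(w',L'w)+O(m^{22})=O(m^{22}),$$
and in the same way $\omega(Y,w')=O(m^{22})$. The same two estimates give
$$\begin{aligned}
\omega(p,w)&=-|Y|+O(m^{31}),&\omega(p,w')&=O(m^{31}),\\
\omega(p',w)&=O(m^{31}),&\omega(p',w')&=-|Y|+O(m^{31}).
\end{aligned}$$
Finally, \eqref{eq.ham} shows that $\omega(p,p')$ is within $O(m^{84})$ of both
$-\omega(v,LL'v)$ and $\omega(v,L'Lv)$. Adding these and using \eqref{eq.L}, we get
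$\omega(p,p')=O(m^{41})$.

Six vectors in $\R^4$ are dependent, so the Pfaffian of the matrix of their
$\omega$-products vanishes. It is a signed sum over the fifteen ways of dividing the
vectors into three pairs. One term is
$$\pm\,\omega(v,Y)\,\omega(p,w)\,\omega(p',w')=\pm|Y|^3+O(m^{31}).$$
Every other term either pairs $Y$ with one of $p,p',w,w'$, or pairs $p$ with $p'$ or $w'$.
It therefore has a factor that is $O(m^{22})$. The product of its other two factors is
$O(m^{-18})$, since $w$ and $w'$ occur once each and the remaining vectors are bounded.
We conclude that $|Y|^3\le Cm^4$. For small $\ep$ this contradicts \eqref{eq.big}.

\medskip\noindent\textit{Step 4: conclusion.}
By Step 3 and \eqref{eq.big}, $|X|^2+|X'|^2\geq\mu^{82}/C$ on all of $M$. Also
$|\omega(X,X')|\le C\mu^{84}$, by Step 2. Identity \eqref{eq.J} now gives
$$|X+JX'|^2\geq\mu^{82}/C-C\mu^{84}>0 .$$
So $X+JX'$ has no zero, which is impossible since $\chi(M)\neq0$.
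\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.groups}(2)]
Choose finitely many pairwise commuting elements that span $H_1(\Gamma;\R)$, and add
them to the generating set. They are fixed words in the original generators, so in a
$C^r$ small action they are $C^r$ close to the identity. They have a common fixed point
by Theorem \ref{thm.four}, and it is a global fixed point by Lemma \ref{lem.span}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.abc}]
Let $A$ act on row vectors. The space $H_1(\Gamma_A;\R)$ is the direct sum of the line
spanned by $a$ and the cokernel of $A-I$. When the eigenvalue $1$ is semisimple, the
kernel of $A-I$ maps isomorphically onto this cokernel. Choose a basis of the kernel
consisting of integer vectors $v$. The elements $b^v=\prod_jb_j^{v_j}$ commute with one
another and with $a$, and together with $a$ they span $H_1(\Gamma_A;\R)$. In dimension
four, apply Theorem \ref{thm.groups}(2). If the eigenvalue is simple there is just one
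$b^v$. Theorem \ref{thm.two} then gives a common fixed point of $a$ and $b^v$, and it is
global by Lemma \ref{lem.span}.
\end{proof}

\end{document}
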